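\documentclass[11pt]{article}

\usepackage{latexsym}
\usepackage{amsmath,amssymb}

\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\fA{{\mathfrak A}}
\def\fB{{\mathfrak B}}
\def\Mat{{\rm Mat}}
\def\Ad{{\rm Ad}\,}
\def\Tr{{\rm Tr}}
\def\id{{\rm id}}
\def\vtimes{\mathbin{\bar\otimes}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newenvironment{verif}{\noindent{\it Proof.}}
{\hfill\rule{0.5em}{0.5em}\medskip}

\begin{document}

\title{\bf Entropy in type I extensions of\\
arbitrary von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is shown that the CNT-entropy and the Sauvageot--Thouvenot entropy
coincide for every unital C$^*$-dynamical system. We deduce that the
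entropy w.r.t.\ any invariant normal state is unchanged on passing to an
invariant subalgebra which is locally of finite index. In particular, if
$M$ is of type~I and $N$ is an arbitrary von~Neumann algebra, then the
entropy of $\alpha\otimes\beta$ w.r.t.\ any invariant normal state on
$M\vtimes N$ equals that of its restriction to $Z(M)\vtimes N$, and for
product states
$h_{\phi\otimes\psi}(\alpha\otimes\beta)
=h_\phi(\alpha|_{Z(M)})+h_\psi(\beta)$.
There is no analogous result for topological entropy.
\end{abstract}


\section{Introduction}

Non-commutative entropy has mostly been studied under an approximation
hypothesis, nuclearity for C$^*$-algebras and injectivity for von~Neumann
algebras. This is also the setting of the work of Neshveyev and
St{\o}rmer on type~I algebras. Their main theorem \cite[Theorem~5]{NS}
identifies the entropy of an automorphism of a type~I von~Neumann algebra
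with the classical entropy of its action on the center. They also proved
that entropy is additive on the tensor product of a type~I system with an
injective one \cite[Theorem~9]{NS}. Both results rest on the invariance
of entropy under passage to a subalgebra of finite index. This they
obtained for injective algebras, given an expectation which preserves the
state and commutes with the automorphism.

We shall show that none of these side conditions is needed. Entropy is
unchanged on passing to any invariant subalgebra which is locally of
finite index, whatever the algebras and the invariant normal state may be
(Theorem~\ref{index}). The center of a type~I algebra is the basic
example. The theorem on the center thus remains true after tensoring with
an arbitrary system, even for states which are not product states, and
the tensor product formula holds without injectivity
(Theorem~\ref{typeI}). The main step is Theorem~\ref{equal}, which says
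that the entropies of Connes, Narnhofer and Thirring~\cite{CNT} and of
Sauvageot and Thouvenot~\cite{ST} always coincide. This was known for
nuclear C$^*$-algebras~\cite{ST} and injective von~Neumann
algebras~\cite{NS}, and as far as we know only under approximation
hypotheses of this kind; see~\cite{NS2} for an account of the theory. At
the end we disprove the conjecture of Brown~\cite{Br} that inner
automorphisms of type~I C$^*$-algebras have zero topological entropy.

Without injectivity several channels need not be approximately contained
in a single one. The idea of the proof is that their translates by random
times become jointly measurable once we condition on a bounded number of
letters of a coupled process. Conditioning on randomly chosen variables
is the pinning method of Montanari~\cite{Mo} and Raghavendra and
Tan~\cite{RT}, applied to quantum states by Brand\~ao and
Harrow~\cite{BH}. That conditional independence produces commuting
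algebras goes back to Petz~\cite{Pe} and to~\cite{HJPW}. The finite index
estimate is adapted from~\cite{GN,NS}.

We write $h_\phi(\alpha)$ for the CNT-entropy, $h'_\phi(\alpha)$ for the
ST-entropy, and $h^{ab}_\phi(\alpha)$ for the quantity obtained by
allowing in the definition of $h_\phi(\alpha)$ only channels with abelian
domain. Relative entropy is denoted by $S(\psi\|\phi)$, so that for
matrices it is $\Tr\,Q_\psi(\log Q_\psi-\log Q_\phi)$. All C$^*$-algebras
and inclusions are unital. States of W$^*$-dynamical systems are normal,
but need not be faithful.

\bigskip

\section{Main results}

We begin by comparing the two entropies, and it will be convenient to do
so in probabilistic language. A state $\lambda$ on $A\otimes C(F)$, $F$ a
finite set, couples $A$ to an $F$-valued random variable $X$. Let
$\phi=\lambda|_A$, let $\phi_x$ be the state on $A$ conditioned on $X=x$,
and put
$$
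I(X;A)=\sum_x\P(X=x)S(\phi_x\|\phi),\qquad H(X|A)=H(X)-I(X;A).
$$
For the properties of relative entropy see \cite[Chapter~5]{OP}.
Monotonicity and Donald's identity
\begin{equation}\label{donald}
\sum_x\P(X=x)S(\phi_x\|\psi)=I(X;A)+S(\phi\|\psi)
\end{equation}
give the usual rules: $0\le I(X;A)\le H(X)$, $I(X;A)$ increases with $A$,
and $H(X,Y|A)=H(Y|A)+H(X|A,Y)$. In particular $H(\,\cdot\,|A)$ is
subadditive and $I(X;A)\le I(Y;A)+H(X|Y)$. Conditioning on a two-valued
variable changes $I(X;A)$ by at most $\log2$, so $I_\lambda(X;A)$ is
affine in $\lambda$ up to an error $\log 2$. Applying this, as
in~\cite{AF}, to
$\lambda+(\lambda-\lambda')_-=\lambda'+(\lambda-\lambda')_+$ we get
\begin{equation}\label{cont}
|I_\lambda(X;A)-I_{\lambda'}(X;A)|\le\|\lambda-\lambda'\|\log|F|+3.
\end{equation}

A {\it process coupled to} $(A,\phi,\alpha)$ is a state $\lambda$ on
$A\otimes C(F^\Z)$ with $\lambda|_A=\phi$ which is invariant under the
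product of $\alpha$ and the shift $X_k\mapsto X_{k+1}$ of the coordinate
variables. Denote by $h(X)$ the classical entropy of the process. The
limit
$$
I(\lambda)=\lim_{n\to\infty}\frac1nI(X_1,\ldots,X_n;A)
$$
exists by subadditivity and is affine in $\lambda$. We extend it by
homogeneity to an additive function on the invariant positive
functionals. A coupled process defines an equivariant unital completely
positive map of $A$ into the $L^\infty$-space of $X$. Hence any
stationary process joined with $X$ can be added to the coupling so as to
be conditionally independent of $A$ given $X$.

By definition $h'_\phi(\alpha)$ is the supremum of $h(X)-H(X_0|A)$ over
all coupled processes, and this difference is at most $I(\lambda)$. The
inequality $h_\phi(\alpha)\le h'_\phi(\alpha)$ of
\cite[Proposition~4.1]{ST} holds for all C$^*$-algebras, as pointed out
in~\cite{NS}. Thus
\begin{equation}\label{chain}
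h^{ab}_\phi(\alpha)\le h_\phi(\alpha)\le h'_\phi(\alpha)
\le\sup_\lambda I(\lambda).
\end{equation}

A {\it measurement} in $A$ is a finite family $\Lambda=(\Lambda_z)_z$ of
positive elements with sum~$1$, in other words a channel with abelian
domain. Its outcome $Z$ has a joint distribution with any coupled
process, given by $\E(f1_{\{Z=z\}})=\lambda(\Lambda_z\otimes f)$. If $Y$
is a process coupled to $(A,\phi,\alpha^m)$, then $Y_0,Y_1,\ldots$ form
an abelian model for the channels $\Lambda,\alpha^m(\Lambda),\ldots$, and
the definition of CNT-entropy gives
\begin{equation}\label{lower}
m\,h^{ab}_\phi(\alpha)\ge h(Y)-H(Y_0|Z).
\end{equation}

To close the chain (\ref{chain}) we need three lemmas and a proposition.

\begin{lemma}\label{bern}
The supremum in (\ref{chain}) does not change if we allow only processes
whose variables are independent and uniformly distributed on a set with
at least two elements.
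\end{lemma}

\begin{verif}
Let $X$ be a coupled process with values in $F$, and put $d=2|F|$. We
claim that $X$ has a stationary joining with the uniform Bernoulli
process $U$ on $d$ letters such that $h(X,U)\le\log d$.

If $X$ is ergodic, so is its product with an independent Bernoulli
process of entropy $\log d-h(X)$. This product has entropy $\log d$. By
Sinai's theorem an ergodic system of entropy at least $\log d$ has $U$ as
a factor, and the claim follows. In general, since entropy is upper
semicontinuous, the shift-invariant measures on
$(F\times\{1,\ldots,d\})^\Z$ with uniform Bernoulli second marginal and
entropy at most $\log d$ form a Borel set. By the Jankov--von~Neumann
theorem \cite[18.1]{Ke} the passage to the first marginal has a
universally measurable right inverse on the image of this set, which
contains all ergodic measures. Integrate this inverse over the ergodic
decomposition of $X$. The entropy of the integral is the integral of the
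entropies, so we obtain the required joining.

Now add $U$ to the coupling. Since
$H(X_1,\ldots,X_n|U_1,\ldots,U_n)=o(n)$, we have
$I(X_1,\ldots,X_n;A)\le I(U_1,\ldots,U_n;A)+o(n)$.
\end{verif}

The next lemma says that relative entropy is attained by a measurement up
to a small error. For tensor powers of matrix algebras results of this
kind go back to~\cite{HP}. We need a bound which does not involve the
algebra.

\begin{lemma}\label{meas}
Let $\psi$ and $\phi$ be states on $A$ with $\psi\le D\phi$, where
$D\ge2$ is an integer, and put $L=\lceil\log D\rceil$. There is a
measurement $(\Lambda_z)_{z=1}^{3D}$ in $A$ such that
$$
\sum_z\psi(\Lambda_z)\log z\ge S(\psi\|\phi)-4,\qquad
\sum_z\phi(\Lambda_z)z\le7L^2.
$$
\end{lemma}

\begin{verif}
For $r>0$ let
$f(r)=\inf_{x\in A}\{\psi((1-x)^*(1-x))+r\phi(xx^*)\}$. This function is
increasing, $f\le1$, and
$f(r)\ge\inf_{a\in\C}\{|1-a|^2+r|a|^2/D\}=r/(r+D)$. Kosaki's formula
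(\cite{Ko}, \cite[Theorem~5.11]{OP}) states that $S(\psi\|\phi)$ is the
supremum of
$$
\log n-\int_{1/n}^\infty\Bigl(\psi\bigl((1-x(t))^*(1-x(t))\bigr)
+t^{-1}\phi\bigl(x(t)x(t)^*\bigr)\Bigr)\frac{dt}t
$$
over $n\in\N$ and $A$-valued step functions $x(t)$. Hence
$$
S(\psi\|\phi)\le\int_1^\infty(1-f(r))\frac{dr}r
\le1+\sum_{j=0}^{L-1}(1-f(e^j)).
$$
Choose $x_j$ and $y_j=1-x_j$ such that
$\psi(y_j^*y_j)+e^j\phi(x_jx_j^*)\le f(e^j)+1/L$, and put
$$
T=eL\sum_{j=0}^{L-1}e^jx_jx_j^*,\qquad R=e^L(1+T)(e^L+T)^{-1}.
$$
Then $1\le R\le e^L\le3D$ and $\phi(R)\le1+\phi(T)\le7L^2$.

If $x+y=1$ then $(1+Lxx^*)^{-1}\le y^*y+1/L$. Indeed, for a vector $\xi$
and $\eta=(1+Lxx^*)^{-1}\xi$ we have
$\|\eta\|^2+L\|x^*\eta\|^2=(\xi,\eta)$, and therefore
$$
(\xi,\eta)=(y\xi,\eta)+(\xi,x^*\eta)
\le(\|y\xi\|^2+\|\xi\|^2/L)^{1/2}(\xi,\eta)^{1/2}.
$$
For $e^j\le r\le e^{j+1}$ we have $T/r\ge Lx_jx_j^*$, so
$(1+T/r)^{-1}\le y_j^*y_j+1/L$. It follows that
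$$
\psi(\log R)=\int_1^{e^L}\psi\bigl(1-(1+T/r)^{-1}\bigr)\frac{dr}r
\ge\sum_{j=0}^{L-1}\Bigl(1-f(e^j)-\frac2L\Bigr)\ge S(\psi\|\phi)-3.
$$
Finally let $\Lambda_z=\max(0,1-|R-z|)$. Then $\sum_z\Lambda_z=1$,
$\sum_zz\Lambda_z=R$ and $\sum_z\Lambda_z\log z\ge\log R-\log2$.
\end{verif}

Given a state $\omega$ on a C$^*$-algebra $B$, let $\bar B=eB^{**}e$,
where $e$ is the support of $\omega$. Then $\omega$ is a faithful normal
state on $\bar B$. Let $\Omega$ be its cyclic vector, $\Delta$ its
modular operator, and put
$$
\langle x,y\rangle=(\Delta^{1/2}x\Omega,y\Omega),\qquad
\|x\|_\omega=\langle x,x\rangle^{1/2}\le\|x\|.
$$
A functional $0\le\psi\le\omega$ on $B$ may be regarded as a normal
functional on $\bar B$. By the Radon--Nikodym theorem in the commutant
it has a unique {\it density} $a\in\bar B$, $0\le a\le1$, such that
$\psi=\langle\,\cdot\,,a\rangle$. Put $q(\psi)=\|a\|_\omega^2\le1$.

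If $B\subset C$ and $\omega$ is a state on $C$, compression by the
support of $\omega$ in $C^{**}$ is a normal unital completely positive
map $\theta\colon\bar B\to\bar C$ preserving $\omega$. Such a map is
contractive for $\|\cdot\|_\omega$, and has an adjoint
$\theta^\dagger\colon\bar C\to\bar B$ for $\langle\cdot,\cdot\rangle$
which is again normal, unital, completely positive and
$\omega$-preserving; see~\cite{AC} and \cite[Chapter~8]{OP}. We shall
also use Takesaki's theorem~\cite{Ta}: a von~Neumann subalgebra of
$\bar B$ is the range of an $\omega$-preserving conditional expectation
if and only if it is invariant under the modular group, and the
expectation then commutes with that group. For matrices, estimates like
(i) below can be found in~\cite{CS,Bh}.

\begin{lemma}\label{petz}
In the above situation:

(i) if $0\le\psi\le\omega$ on $C$, then on $\bar C$ we have
$\|\psi-\psi|_B\circ\theta^\dagger\|^2\le q(\psi)-q(\psi|_B)$;

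(ii) the fixed points of $\theta^\dagger\theta$ form a von~Neumann
subalgebra $\mathcal F\subset\bar B$ which is invariant under the modular
group. It contains the density of $\psi|_B$ whenever
$q(\psi|_B)=q(\psi)$, and it commutes with the density of
$\omega(z\,\cdot\,)|_B$ for every central projection $z\in C$.
\end{lemma}

\begin{verif}
Let $a$ be the density of $\psi$. The density of $\psi|_B$ is
$b=\theta^\dagger(a)$, and that of $\psi|_B\circ\theta^\dagger$ is
$\theta(b)$. Thus (i) follows from
$$
\|a-\theta(b)\|_\omega^2
=\|a\|_\omega^2-2\|b\|_\omega^2+\|\theta(b)\|_\omega^2
\le q(\psi)-q(\psi|_B).
$$
If the right side is zero, then $a=\theta(b)$ and so $b\in\mathcal F$.

For $x\in\mathcal F$ the Schwarz inequality gives
$x^*x\le\theta^\dagger(\theta(x)^*\theta(x))\le\theta^\dagger\theta(x^*x)$.
The outer terms have the same value under the faithful state $\omega$, so
equality holds. Hence $\mathcal F$ is a von~Neumann subalgebra, and
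$\theta(\mathcal F)$ lies in the multiplicative domain of
$\theta^\dagger$. A cluster point of the Ces\`aro means of the powers of
$\theta^\dagger\theta$ is an $\omega$-preserving conditional expectation
onto $\mathcal F$, so $\mathcal F$ is invariant under the modular group.
The density of $\omega(z\,\cdot\,)$ is the image $\bar z$ of $z$ in the
center of $\bar C$. For $x\in\mathcal F$ we have
$x\theta^\dagger(\bar z)=\theta^\dagger(\theta(x)\bar z)
=\theta^\dagger(\bar z\theta(x))=\theta^\dagger(\bar z)x$.
\end{verif}

The following result will replace injectivity. The essential point is
that $\ell$ does not depend on $s$.

\begin{proposition}\label{joint}
Let $X$ be a process with values in $F$ coupled to $(A,\phi,\alpha)$, and
let $\varepsilon>0$. There is $\ell\ge1$ with the following property. Let
$\Lambda^1,\ldots,\Lambda^s$ be any measurements in $A$, with outcomes
$Z^1,\ldots,Z^s$ in a finite set $\mathcal Z$, and let
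$c_i\colon F\times\mathcal Z\to[0,1]$ be any functions. Then there exist

(a) integers $k_1,\ldots,k_s,p_1,\ldots,p_\ell$ such that the $s\ell$
differences $p_j-k_i$ are distinct and non-zero,

(b) an event $\mathcal M=\{X_{p_1}=v_1,\ldots,X_{p_\ell}=v_\ell\}$ of
positive probability,

(c) a single measurement in $A$ with outcome
$(Z_1,\ldots,Z_s)\in\mathcal Z^s$,

\noindent such that
$$
\frac1s\sum_{i=1}^s\E\bigl(c_i(X_{k_i},Z_i)\,\big|\,\mathcal M\bigr)
\le\frac1s\sum_{i=1}^s\E\,c_i(X_0,Z^i)+\varepsilon.
$$
\end{proposition}

\begin{verif}
Let $\fA$ be the unital full free product of copies $A_i$ of $A$,
$i\in\Z$. For $J\subset\Z$ put $\fB_J=\fA\otimes C(F^J)$. Given
${\bf k}=(k_i)\in\Z^\Z$, let
$\pi_{\bf k}\colon\fB_\Z\to A\otimes C(F^\Z)$ be the homomorphism which
equals $\alpha^{k_i}$ on $A_i$ and substitutes $X_{k_i}$ for $X_i$. Take
the $k_i$ independent and uniformly distributed in $\{1,\ldots,n\}$, and
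let $\omega$ be a weak$^*$ cluster point, as $n\to\infty$, of the
averages of the states $\lambda\circ\pi_{\bf k}$. Then $\omega$ is
invariant under all permutations of $\Z$, acting simultaneously on the
$A_i$ and the $X_i$. By stationarity, the pair $(A_i,X_i)$ is coupled by
$\omega$ in the same way as $(A,X_0)$ is by $\lambda$.

Put $\psi_{i,x}=\omega(1_{\{X_i=x\}}\,\cdot\,)$. If $i\notin J$ and
$\Z\setminus J$ is infinite, then by permutation invariance
$q(\psi_{i,x}|_{\fB_J})$ depends only on $x$ and the cardinality of $J$.
Denote it by $q_x(|J|)$. By Lemma~\ref{petz}(i) the bounded sequence
$q_x(\ell)$ is increasing. Fix $\ell\ge1$ such that
\begin{equation}\label{pin}
\sum_{x\in F}(q_x(\ell')-q_x(\ell))^{1/2}<\varepsilon/3\quad
\hbox{for all finite }\ell'\ge\ell.
\end{equation}
Put $P=\{-1,-2,\ldots\}$ and $P_\ell=\{-1,\ldots,-\ell\}$.

Now let $\Lambda^i$ and $c_i$ be given, and put
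$c_0=s^{-1}\sum_i\E\,c_i(X_0,Z^i)$. For a measurement
$\Gamma=(\Gamma_z)_{z\in\mathcal Z^s}$ in $\fB_J$ or $\bar\fB_J$, where
$J\subset P$, define
$$
c(\Gamma)=\frac1s\sum_{i=1}^s\sum_{x\in F}
\psi_{i,x}\Bigl(\sum_zc_i(x,z_i)\Gamma_z\Bigr).
$$

We first find $\Gamma$ in $\bar\fB_P$ with $c(\Gamma)=c_0$. For
$1\le i\le s$ let $a_{i,x}\in\bar\fB_P$ be the density of
$\psi_{i,x}|_{\fB_P}$. Let $B_i$ be the von~Neumann algebra generated by
the orbits of the $a_{i,x}$, $x\in F$, under the modular group. Let
$\mathcal F_j$ be the algebra associated by Lemma~\ref{petz}(ii) with the
inclusion $\fB_P\subset\fB_{P\cup\{j\}}$. Since $P$ and $P\cup\{j\}$ have
the same cardinality, $a_{i,x}\in\mathcal F_j$ for $i\ne j$. On the other
hand $\mathcal F_j$ commutes with every $a_{j,x}$. As $\mathcal F_j$ is
invariant under the modular group, it contains $B_i$ and commutes
with~$B_j$. Thus $B_1,\ldots,B_s$ commute with each other.

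Let $E_i\colon\bar\fB_P\to B_i$ be the $\omega$-preserving conditional
expectation. It is symmetric for $\langle\cdot,\cdot\rangle$ and fixes
$a_{i,x}$, so $\psi_{i,x}\circ E_i=\psi_{i,x}$. Place $\Lambda^i$ in the
copy $A_i$, and let $\bar\Lambda^i$ be its compression to $\bar\fB_P$.
Then
$$
\Gamma_z=E_1(\bar\Lambda^1_{z_1})\cdots E_s(\bar\Lambda^s_{z_s})
$$
is a measurement with $c(\Gamma)=c_0$.

Next we pass from $P$ to $P_\ell$. By Kaplansky's theorem, a measurement
in the bidual of a C$^*$-algebra is a strong limit of measurements in any
dense increasing union of C$^*$-subalgebras. (Approximate
$\Gamma_z^{1/2}$ strongly$^*$ by contractions $b_z$, take $gb_z^*b_zg$
with $g=\max(1,\sum_zb_z^*b_z)^{-1/2}$, and add the defect to one of
these elements.) So for some finite $\ell'\ge\ell$ there is a measurement
in $\fB_{P_{\ell'}}$ with $c<c_0+\varepsilon/3$. Compress it to
$\bar\fB_{P_{\ell'}}$ and apply the map $\theta^\dagger$ associated with
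$\fB_{P_\ell}\subset\fB_{P_{\ell'}}$. By Lemma~\ref{petz}(i) and
(\ref{pin}) we get a measurement in $\bar\fB_{P_\ell}$ with
$c<c_0+2\varepsilon/3$. Approximating once more we find a measurement
$\Gamma$ in $\fB_{P_\ell}$ with $c(\Gamma)<c_0+\varepsilon$. It is a
family $(\Gamma^v)_{v\in F^\ell}$ of measurements in $\fA$.

We have $c(\Gamma)=\omega(b)$ for the positive element
$$
b=\frac1s\sum_{i,x,z}c_i(x,z_i)1_{\{X_i=x\}}\Gamma_z\in\fB_\Z.
$$
With $p_j=k_{-j}$, condition (a) holds with probability tending to $1$ as
$n\to\infty$. Hence there is ${\bf k}$ satisfying (a) such that
$\lambda(\pi_{\bf k}(b))<c_0+\varepsilon$. But $\lambda(\pi_{\bf k}(b))$
is the mean, over the values $v$ of $(X_{p_1},\ldots,X_{p_\ell})$, of the
left side of the required inequality for the measurement
$\pi_{\bf k}(\Gamma^v)$. So some $v$ will do.
\end{verif}

\begin{theorem}\label{equal}
For every C$^*$-dynamical system $(A,\phi,\alpha)$ we have
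$$
h^{ab}_\phi(\alpha)=h_\phi(\alpha)=h'_\phi(\alpha)=\sup_\lambda I(\lambda).
$$
\end{theorem}

\begin{verif}
By (\ref{chain}) and Lemma~\ref{bern} it suffices to show that
$h^{ab}_\phi(\alpha)\ge I(\lambda)$ when $X$ is the uniform Bernoulli
process on $d\ge2$ letters. Fix $0<\varepsilon<1$ and $m\in\N$, and put
$$
K=\lceil\varepsilon^{-3}\rceil,\qquad D=d^m,\qquad L=\lceil\log D\rceil.
$$
The blocks $W_k=(X_{km},\ldots,X_{km+m-1})$ form a uniform Bernoulli
process on $D$ letters coupled to $(A,\phi,\alpha^m)$. Let $\phi_w$ be
the state conditioned on $W_0=w$. Then $\phi_w\le D\phi$. Let $\Lambda^w$
be the measurement given by Lemma~\ref{meas} for $\phi_w$ and $\phi$,
with outcome $Z^w$, and consider the non-negative functions
$$
c_w(u,z)=D\,\delta_{uw}\log\frac{3D}z+\frac z{L^2},\qquad 1\le z\le3D.
$$
We have $\E\,c_w(W_0,Z^w)\le\log(3D)-S(\phi_w\|\phi)+11$. The average of
the right side over $w$ is at most $H(W_0|A)+13$.

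Take $\ell$ from Proposition~\ref{joint} for the process $W$ and the
error $(\max_{w,u,z}c_w(u,z))^{-1}$. Put $s=KD^{\ell+1}$, and let
$w_1,\ldots,w_s$ be a list in which each letter occurs $KD^\ell$ times.
The proposition gives $k_i$, $p_j$, $v_j$ and a measurement with outcome
$Z=(Z_1,\ldots,Z_s)$ such that
\begin{equation}\label{cost}
\frac1s\sum_{i=1}^s
\E\bigl(c_{w_i}(W_{k_i},Z_i)\,\big|\,\chi_0=1\bigr)\le H(W_0|A)+14,
\end{equation}
where $\chi_t$ is the indicator of the event
$\{W_{t+p_j}=v_j\hbox{ for all }j\}$.

We shall recode $W$ so that almost every letter is recorded exactly once,
at a time $t$ with $\chi_t=1$. For $k\in\Z$ put
$$
O_k=\{i:\ w_i=W_k,\ \chi_{k-k_i}=1\}.
$$
By (a) the variables $W_k,\chi_{k-k_1},\ldots,\chi_{k-k_s}$ are
independent. So $|O_k|$ is binomial with parameters $KD^\ell$ and
$D^{-\ell}$; its mean is $K$ and its variance is at most $K$. If
$|O_k|\ge(1-\varepsilon)K$, choose $J_k$ uniformly at random in $O_k$.
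Otherwise put $J_k=0$. Given $W$, these choices are made independently of
each other and of $A$. By Chebyshev's inequality
$\P(J_k=0)\le\varepsilon$. Define a process $Y$ coupled to
$(A,\phi,\alpha^m)$ by
$$
Y_t=(\chi_t,U_{t,1},\ldots,U_{t,s}),\qquad U_{t,i}=1_{\{J_{t+k_i}=i\}}.
$$
The process $J$ is a factor of $Y$, and $W_k=w_{J_k}$ when $J_k\ne0$.
Hence
\begin{equation}\label{hY}
h(Y)\ge h(J)\ge\log D-H(W_0|J_0)\ge(1-\varepsilon)\log D.
\end{equation}

It remains to estimate $H(Y_0|Z)$. All the $U_{0,i}$ vanish unless
$\chi_0=1$. Denoting by a prime conditioning on this event, we therefore
have
$$
H(Y_0|Z)\le\log2+D^{-\ell}\sum_{i=1}^sH'(U_{0,i}|Z_i).
$$
Put $r(z)=z/(6DKL^2)\le1/2$. Entropy is at most cross-entropy, and
$-\log(1-r)\le2r$, so
$$
H'(U_{0,i}|Z_i)\le\E'\bigl(-U_{0,i}\log r(Z_i)+2r(Z_i)\bigr).
$$
By construction
$\E(U_{0,i}|W,Z)\le1_{\{W_{k_i}=w_i\}}/((1-\varepsilon)K)$. Moreover
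$\P'(W_{k_i}=w_i)=1/D$ by (a), and
$-\log r(z)=\log(3D/z)+\log(2KL^2)$. Thus
$$
H'(U_{0,i}|Z_i)\le\frac1{(1-\varepsilon)KD}
\Bigl(\E'c_{w_i}(W_{k_i},Z_i)+\log(2KL^2)\Bigr).
$$
We sum over $i$ and use (\ref{cost}), recalling that $s=KD^{\ell+1}$.
Together with (\ref{lower}) and (\ref{hY}) this gives
$$
m\,h^{ab}_\phi(\alpha)\ge(1-\varepsilon)\log D-\log2
-\frac{H(W_0|A)+14+\log(2KL^2)}{1-\varepsilon}.
$$
Here $\log L=O(\log m)$ and $m^{-1}H(W_0|A)\to\log d-I(\lambda)$. Divide
by $m$, let $m\to\infty$ and then $\varepsilon\to0$.
\end{verif}

To treat states which are not preserved by a conditional expectation we
need a way to move a coupling from one invariant state to another. Let
$\lambda$ be a process coupled to a W$^*$-dynamical system with algebra
$M$ and automorphism $\alpha$. In the GNS-representation of $\lambda$, in
which $M$ acts normally, let $\xi_0$ be the cyclic vector and $H_0$ the
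space of vectors fixed by the canonical unitary. Each $\xi\in H_0$
defines an invariant functional $\omega_\xi$ on $M\otimes C(F^\Z)$, and
$0\le I(\omega_\xi)\le\|\xi\|^2\log|F|$. Since $I$ is additive and
$\omega_{\xi+\eta}+\omega_{\xi-\eta}=2\omega_\xi+2\omega_\eta$, there is
a bounded positive operator $G$ on $H_0$ such that
$$
I(\omega_\xi)=(G\xi,\xi).
$$
Unitaries of the fixed point algebra $M^\alpha$ preserve $H_0$ and this
quadratic form, so $G$ commutes with $M^\alpha$. For $t\ge0$ let $P_t$ be
the spectral projection of $G$ corresponding to $(t,\infty)$, and let
$z_t\in Z(M^\alpha)$ be the support of the representation of $M^\alpha$
on $P_tH_0$.

\begin{lemma}\label{spread}
We have $I(\lambda)=\int_0^\infty\|P_t\xi_0\|^2dt$, and for every
$\alpha$-invariant normal state $\psi$ on $M$,
$$
h_\psi(\alpha)\ge\int_0^\infty\psi(z_t)\,dt.
$$
\end{lemma}

\begin{verif}
The first formula is the spectral theorem. For the second, note that an
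invariant normal functional is determined by its restriction to
$M^\alpha$, since the Ces\`aro means of any element have a weak cluster
point in $M^\alpha$. Fix $\delta>0$ and put $y_0=1-z_\delta$,
$y_j=z_{j\delta}-z_{(j+1)\delta}$ for $j\ge1$. Only finitely many $y_j$
are non-zero. The functionals $\psi_j=\psi(y_j\,\cdot\,y_j)$ are
invariant, and their sum is $\psi$ because this is so on $M^\alpha$.

For $j\ge1$ the algebra $M^\alpha z_{j\delta}$ acts faithfully on
$P_{j\delta}H_0$. Hence there are vectors $\xi_{jn}\in P_{j\delta}H_0$
such that $\lambda_j=\sum_n\omega_{\xi_{jn}}$ agrees with $\psi_j$ on
$M^\alpha$, and so on $M$. We have $I(\lambda_j)\ge j\delta\psi(y_j)$.
Let $\lambda_0$ couple $\psi_0$ to a constant process. Then
$\sum_j\lambda_j$ is a process coupled to $(M,\psi,\alpha)$, and
Theorem~\ref{equal} gives
$$
h_\psi(\alpha)\ge\sum_{j\ge1}j\delta\,\psi(y_j)
=\delta\sum_{j\ge1}\psi(z_{j\delta}).
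$$
Let $\delta\to0$.
\end{verif}

For nuclear algebras the next statement should be compared with
\cite[VII.5]{CNT}.

\begin{corollary}
For any automorphism $\alpha$ of any C$^*$-algebra $A$, the entropy
$h_\phi(\alpha)$ is an affine function of the invariant state $\phi$, and
$h_\phi(\alpha^n)=|n|h_\phi(\alpha)$ for $n\ne0$.
\end{corollary}

\begin{verif}
The inequality $h_\phi(\alpha^n)\le|n|h_\phi(\alpha)$ always holds. The
opposite one follows from Theorem~\ref{equal} by grouping a process into
blocks. Concavity follows from the same theorem by mixing processes. To
prove convexity we may replace $A$ by $A^{**}$. Let
$\phi=a\phi_1+(1-a)\phi_2$, and let $\lambda$ be coupled to $\phi$. Since
$\|P_t\xi_0\|^2\le\phi(z_t)$, Lemma~\ref{spread} gives
$I(\lambda)\le ah_{\phi_1}(\alpha)+(1-a)h_{\phi_2}(\alpha)$.
\end{verif}

Let us say that an inclusion $N\subset M$ of von~Neumann algebras is
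{\it locally of finite index} if there are a faithful normal conditional
expectation $E_0\colon M\to N$ and a net of projections $p\in M$,
converging strongly to~$1$, such that for each $p$ there is $c>0$ with
$$
E_0(x)\ge c\,pxp\quad\hbox{for all }x\in M^+.
$$
For $p=1$ this is the Pimsner--Popa condition used in~\cite{NS}. In the
following theorem neither $E_0$ nor the projections need bear any
relation to $\phi$ or $\alpha$.

\begin{theorem}\label{index}
Let $(M,\phi,\alpha)$ be a W$^*$-dynamical system and $N\subset M$ a
von~Neumann subalgebra with $\alpha(N)=N$ which is locally of finite
index. Then $h_\phi(\alpha)=h_\phi(\alpha|_N)$.
\end{theorem}

\begin{verif}
We first show that for every process $\lambda$ coupled to an invariant
normal state on $M$,
\begin{equation}\label{same}
I(\lambda)=I(\lambda|_{N\otimes C(F^\Z)}).
\end{equation}
Let $p$ and $c$ be as in the definition, and put
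$\lambda'=\lambda(p\,\cdot\,p)/\lambda(p)$. Then
$\|\lambda-\lambda'\|\le3\lambda(1-p)^{1/2}$. Let $\psi=\lambda'|_M$, and
let $\psi_x$ be the conditional states of $\lambda'$ given
$X=(X_1,\ldots,X_n)$. They are supported by $p$, so
$\psi_x\le c^{-1}\psi_x\circ E_0$. By \cite[Theorem~5.15]{OP}, applied
after cutting down by the support of $\psi|_N$,
$$
S(\psi_x\|\psi\circ E_0)
=S(\psi_x|_N\|\psi|_N)+S(\psi_x\|\psi_x\circ E_0)
\le S(\psi_x|_N\|\psi|_N)-\log c.
$$
By (\ref{donald}) it follows that
$I_{\lambda'}(X;M)\le I_{\lambda'}(X;N)-\log c$, and then by (\ref{cont})
$$
0\le I_\lambda(X;M)-I_\lambda(X;N)
\le6n\lambda(1-p)^{1/2}\log|F|+6-\log c.
$$
Divide by $n$, let $n\to\infty$ and then $p\to1$. This proves
(\ref{same}), and by Theorem~\ref{equal} we get
$h_\phi(\alpha)\le h_\phi(\alpha|_N)$.

For the converse we construct an equivariant substitute for $E_0$. Taking
weak limits along a fixed free ultrafilter, put
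$$
E_1(x)=\lim_n\frac1n\sum_{k=1}^n\alpha^{-k}E_0\alpha^k(x),\qquad
\bar p=\lim_n\frac1n\sum_{k=1}^n\alpha^{-k}(p).
$$
For $x\ge0$ the function $y\mapsto\|x^{1/2}y\xi\|^2$ is convex and weakly
lower semicontinuous, so $E_1(x)\ge c\,\bar px\bar p$. Let $E_2$ be the
normal part of $E_1$; thus for $\rho\in M_*$ the functional
$\rho\circ E_2$ is the normal part of $\rho\circ E_1$. Then
$E_2\colon M\to N$ is a positive $N$-bimodule map commuting with
$\alpha$, and still $E_2(x)\ge c\,\bar px\bar p$. The element $g=E_2(1)$
is central in $N$ and fixed by $\alpha$. Let $e$ be its support, and put
$$
E(x)=\lim_{\delta\downarrow0}(g+\delta)^{-1}E_2(x).
$$
This is a normal positive $N$-bimodule map commuting with $\alpha$, and
$E(1)=e$. Since $\phi((1-\bar p)^2)\le\phi(1-p)\to0$, we have
\begin{equation}\label{faith}
x\ge0,\ E(x)=0\quad\Longrightarrow\quad\phi(x)=0.
\end{equation}
In particular $\phi(e)=1$.

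Now let $\lambda_N$ be a process coupled to $(N,\phi|_N,\alpha|_N)$. Then
$\lambda=\lambda_N\circ(E\otimes\id)$ extends $\lambda_N$ and is coupled
to $(M,\phi\circ E,\alpha)$. Let $\xi_0$, $G$, $P_t$, $z_t$ be associated
with $\lambda$ as above, and let $\mathcal K$ be the closure of
$(N\otimes C(F^\Z))\xi_0$. The reflection in $\mathcal K$ preserves $H_0$
and commutes with $N\otimes C(F^\Z)$. By (\ref{same}) it preserves the
form $I(\omega_\xi)$, so it commutes with $G$. Hence
$\xi_t=P_t\xi_0\in\mathcal K$.

For $\xi\in\mathcal K$ we have $\omega_\xi(x)=\omega_\xi(E(x))$,
$x\in M$, by the bimodule property. Thus
$\omega_{\xi_t}(E(1-z_t))=\omega_{\xi_t}(1-z_t)=0$. If $s_t\in N$ is the
support of $\omega_{\xi_t}|_N$, it follows that $E(s_t(1-z_t)s_t)=0$, and
by (\ref{faith}) that $\phi(s_t(1-z_t)s_t)=0$. Therefore
$$
\phi(s_t)=\phi(z_ts_t)\le\phi(z_t)^{1/2}\phi(s_t)^{1/2},\qquad
\|\xi_t\|^2=(s_t\xi_0,\xi_t)\le\phi(s_t)^{1/2}\|\xi_t\|.
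$$
So $\|\xi_t\|^2\le\phi(s_t)\le\phi(z_t)$. By Lemma~\ref{spread} we
conclude that $h_\phi(\alpha)\ge I(\lambda)=I(\lambda_N)$, and by
Theorem~\ref{equal} that $h_\phi(\alpha)\ge h_\phi(\alpha|_N)$.
\end{verif}

\begin{theorem}\label{typeI}
Let $M$ be a von~Neumann algebra of type~I and $N$ an arbitrary
von~Neumann algebra, with automorphisms $\alpha$ and $\beta$. Let
$\omega$ be any $\alpha\otimes\beta$-invariant normal state on
$M\vtimes N$, with marginals $\phi$ and $\psi$. Then
$$
h_\omega(\alpha\otimes\beta)
=h_\omega\bigl((\alpha\otimes\beta)|_{Z(M)\vtimes N}\bigr)
\le h_\phi(\alpha|_{Z(M)})+h_\psi(\beta).
$$
If $\omega=\phi\otimes\psi$, then
$$
h_{\phi\otimes\psi}(\alpha\otimes\beta)
=h_\phi(\alpha|_{Z(M)})+h_\psi(\beta)=h_\phi(\alpha)+h_\psi(\beta).
$$
\end{theorem}

\begin{verif}
Cutting $M$ down by the support of $\phi$ changes none of the entropies,
so we may assume that $\phi$ is faithful. Then
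$M=\bigoplus_{n\le\infty}Z_n\vtimes B(H_n)$, where $Z_n$ is abelian and
$H_n$ is separable of dimension $n$. Choose a faithful normal state
$\rho_n$ on each $B(H_n)$, and put $E_0=\bigoplus_n\id\otimes\rho_n$. Let
$p_r$ be the sum of the units of the summands with $n\le r$ and of
$1\otimes e_r$, where $e_r\in B(H_\infty)$ projects onto the first $r$
eigenvectors of the density of $\rho_\infty$. The map
$x\mapsto\Tr(x)1-x/r$ is completely positive on $\Mat_n(\C)$ for
$n\le r$. Hence $x\mapsto E_0(x)-c\,p_rxp_r$ is completely positive for
small $c>0$. So $E_0\otimes\id$ and the projections $p_r\otimes1$ show
that $Z(M)\vtimes N\subset M\vtimes N$ is locally of finite index. The
first equality now follows from Theorem~\ref{index}.

Let $X$ be a process coupled to $Z(M)\vtimes N$. Let $V_0$ be a finite
partition of unity by projections in $Z(M)$, and $V_k=\alpha^k(V_0)$.
Then $(X,V)$ is a process coupled to $(N,\psi,\beta)$. By the chain rule
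$$
H(X_1,V_1,\ldots,X_n,V_n|N)\le H(V_1,\ldots,V_n)+nH(X_0|N,V_0).
$$
Therefore, by Theorem~\ref{equal},
$$
h_\psi(\beta)\ge h(X,V)-h(V)-H(X_0|N,V_0)
\ge h(X)-h(V)-H(X_0|N,V_0),
$$
where $h(V)\le h_\phi(\alpha|_{Z(M)})$. As $V_0$ is refined,
$H(X_0|N,V_0)$ decreases to $H(X_0|Z(M)\vtimes N)$, by the martingale
property of relative entropy \cite[Corollary~5.12]{OP}. Thus
$$
h(X)-H(X_0|Z(M)\vtimes N)\le h_\phi(\alpha|_{Z(M)})+h_\psi(\beta).
$$
Taking the supremum over $X$ and using Theorem~\ref{equal} once more we
obtain the inequality in the statement.

For product states we always have
$h_{\phi\otimes\psi}(\alpha\otimes\beta)\ge h_\phi(\alpha)+h_\psi(\beta)$,
see \cite[Lemma~3.4]{SV}. Finally $h_\phi(\alpha)=h_\phi(\alpha|_{Z(M)})$
by the case $N=\C$ of the first equality.
\end{verif}

The case $N=\C$ is \cite[Theorem~5]{NS}, and the case of injective $N$
and a product state is \cite[Theorem~9]{NS}. The assumption on $M$ cannot
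simply be dropped, since additivity fails in general~\cite{NST}.
\medskip

Entropy does not change on passing to the weak closure in the
GNS-representation \cite[VII.2]{CNT}, so we have

\begin{corollary}
Let $(A,\phi,\alpha)$ and $(B,\psi,\beta)$ be C$^*$-dynamical systems
with $A$ of type~I and $B$ arbitrary. Then
$h_{\phi\otimes\psi}(\alpha\otimes\beta)=h_\phi(\alpha)+h_\psi(\beta)$.
\end{corollary}

By \cite[Corollary~7]{NS} an inner automorphism of a type~I C$^*$-algebra
has zero entropy for every invariant state. Brown~\cite{Br} conjectured
that its topological entropy $ht$ is also zero, and suggested a
variational principle for type~I algebras as a way to prove this. We show
that both statements are false. Recall from~\cite{V} that
$$
ht(\alpha)=\sup_{\Sigma,\delta}\limsup_n\frac1n\log
rcp(\Sigma\cup\ldots\cup\alpha^{n-1}(\Sigma),\delta),
$$
where $\Sigma\subset A$ is finite and $rcp(\Sigma,\delta)$ is the least
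rank of a finite-dimensional algebra $B$ admitting unital completely
positive maps $A\to B\to A$ whose composition is within $\delta$ of the
identity on $\Sigma$.

\begin{proposition}
There are a separable unital type~I C$^*$-algebra $A$ and a unitary
$u\in A$ such that $ht(\Ad u)=\infty$.
\end{proposition}

\begin{verif}
Let $C$ be the full group C$^*$-algebra of $\Z_2*\Z_2*\Z_2$, with
generators $g_0,g_1,g_2$. The group contains the free group on two
generators with index two, so $C$ is residually finite-dimensional and
not exact, see~\cite{BO}. Call a representation $\rho$ of $C$
{\it $(\delta,R)$-approximable} if there are unital completely positive
maps $C\to\Mat_R(\C)\to B(H_\rho)$ whose composition differs from $\rho$
by at most $\delta$ on each $g_j$. This property passes to
subrepresentations and to larger $R$.

We claim that there is $\delta>0$ such that for every $R$ some
finite-dimensional representation is not $(\delta,R)$-approximable.
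Suppose not, and let $\rho$ be a faithful direct sum of
finite-dimensional representations. Taking weak limits of approximations
of its finite partial sums, we see that for every $\delta$ it is
$(\delta,R)$-approximable for some $R$. By a multiplicative domain
argument, unital completely positive maps which converge in norm to
$\rho$ on the unitaries $g_j$ converge to $\rho$ on all of $C$. So $\rho$
is a nuclear map and $C$ is exact, a contradiction.

Choose finite-dimensional representations $\rho_m$ which are not
$(\delta,2^{m^2})$-approximable. After adding to $\rho_m$ its two cyclic
permutations we may assume that $\rho_m(g_j)=v_m^j\rho_m(g_0)v_m^{-j}$
for a unitary $v_m$. Let $u_m$ be a unitary with $u_m^m=v_m$ and
$\|u_m-1\|\le\pi/m$. Let $A\subset\prod_mB(H_{\rho_m})$ be generated by
the $c_0$-sum of the factors and the self-adjoint unitary
$a=(\rho_m(g_0))_m$. The quotient of $A$ by the $c_0$-sum has dimension
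at most two, so $A$ is of type~I. It contains $u=(u_m)_m$.

For fixed $m$, the homomorphism $C\to A$ given by
$g_j\mapsto u^{jm}au^{-jm}$ has $m$-th coordinate $\rho_m$. Hence
$rcp(\{a,uau^*,\ldots,u^{2m}au^{-2m}\},\delta)>2^{m^2}$, and
$ht(\Ad u)=\infty$.
\end{verif}

\begin{thebibliography}{HJPW}

\bibitem[AC]{AC} L. Accardi, C. Cecchini, {\it Conditional expectations
in von Neumann algebras and a theorem of Takesaki}, J. Funct. Anal.
{\bf 45} (1982), 245--273.

\bibitem[AF]{AF} R. Alicki, M. Fannes, {\it Continuity of quantum
conditional information}, J. Phys. A {\bf 37} (2004), L55--L57.

\bibitem[Bh]{Bh} S. Bhattacharya, {\it Approximate recoverability and the
quantum data processing inequality}, arXiv:2309.02074.

\bibitem[BH]{BH} F.G.S.L. Brand\~ao, A.W. Harrow, {\it Quantum de Finetti
theorems under local measurements with applications}, Comm. Math. Phys.
{\bf 353} (2017), 469--506.

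\bibitem[Br]{Br} N.P. Brown, {\it Characterizing type I C$^*$-algebras
via entropy}, arXiv:math/0009058.

\bibitem[BO]{BO} N.P. Brown, N. Ozawa, {\it C$^*$-algebras and
finite-dimensional approximations}, Amer. Math. Soc., 2008.

\bibitem[CNT]{CNT} A. Connes, H. Narnhofer, W. Thirring, {\it Dynamical
entropy of C$^*$-algebras and von Neumann algebras}, Comm. Math. Phys.
{\bf 112} (1987), 691--719.

\bibitem[CS]{CS} S. Cree, J. Sorce, {\it Approximate Petz recovery from
the geometry of density operators}, arXiv:2108.10893.

\bibitem[GN]{GN} V.Ya. Golodets, S. Neshveyev, {\it Entropy of
automorphisms of II$_1$-factors arising from the dynamical systems
theory}, arXiv:math/0002082.

\bibitem[HJPW]{HJPW} P. Hayden, R. Jozsa, D. Petz, A. Winter, {\it
Structure of states which satisfy strong subadditivity of quantum entropy
with equality}, Comm. Math. Phys. {\bf 246} (2004), 359--374.

\bibitem[HP]{HP} F. Hiai, D. Petz, {\it The proper formula for relative
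entropy and its asymptotics in quantum probability}, Comm. Math. Phys.
{\bf 143} (1991), 99--114.

\bibitem[Ke]{Ke} A.S. Kechris, {\it Classical descriptive set theory},
Springer, 1995.

\bibitem[Ko]{Ko} H. Kosaki, {\it Relative entropy of states: a
variational expression}, J. Operator Theory {\bf 16} (1986), 335--348.

\bibitem[Mo]{Mo} A. Montanari, {\it Estimating random variables from
random sparse observations}, European Trans. Telecomm. {\bf 19} (2008),
385--403.

\bibitem[NST]{NST} H. Narnhofer, E. St{\o}rmer, W. Thirring, {\it
C$^*$-dynamical systems for which the tensor product formula for entropy
fails}, Ergodic Theory Dynam. Systems {\bf 15} (1995), 961--968.

\bibitem[NS]{NS} S. Neshveyev, E. St{\o}rmer, {\it Entropy in type I
algebras}, Pacific J. Math. {\bf 201} (2001), 421--428;
arXiv:math/0002081.

\bibitem[NS2]{NS2} S. Neshveyev, E. St{\o}rmer, {\it Dynamical entropy in
operator algebras}, Springer, 2006.

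\bibitem[OP]{OP} M. Ohya, D. Petz, {\it Quantum entropy and its use},
Springer, 1993.

\bibitem[Pe]{Pe} D. Petz, {\it Sufficient subalgebras and the relative
entropy of states of a von Neumann algebra}, Comm. Math. Phys. {\bf 105}
(1986), 123--131.

\bibitem[RT]{RT} P. Raghavendra, N. Tan, {\it Approximating CSPs with
global cardinality constraints using SDP hierarchies}, Proc. SODA 2012,
373--387.

\bibitem[ST]{ST} J.-L. Sauvageot, J.-P. Thouvenot, {\it Une nouvelle
d\'efinition de l'entropie dynamique des syst\`emes non commutatifs},
Comm. Math. Phys. {\bf 145} (1992), 411--423.

\bibitem[SV]{SV} E. St{\o}rmer, D. Voiculescu, {\it Entropy of Bogoliubov
automorphisms of the canonical anticommutation relations}, Comm. Math.
Phys. {\bf 133} (1990), 521--542.

\bibitem[Ta]{Ta} M. Takesaki, {\it Conditional expectations in von
Neumann algebras}, J. Funct. Anal. {\bf 9} (1972), 306--321.

\bibitem[V]{V} D. Voiculescu, {\it Dynamical approximation entropies and
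topological entropy in operator algebras}, Comm. Math. Phys. {\bf 170}
(1995), 249--281.

\end{thebibliography}

\end{document}
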